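# Singular solutions of the p-Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of the $p$-Laplace system have Hölder continuous gradients. For the steady Stokes system of a power-law fluid, the same is known in the plane and has been open in higher dimensions. We show that it is false in general. For all sufficiently large $n$ and $p$, the $p$-Stokes system with zero force has a homogeneous weak solution whose symmetric gradient is unbounded. For smooth constitutive laws of Uhlenbeck type with any growth exponent $p\in(1,\infty)$, we show that $C^1$ regularity fails in every dimension $n\ge6$.

## 1. Introduction

Let $\mathcal Eu$ be the symmetric gradient of $u:\mathbb R^n\to\mathbb R^n$. We consider

$$-\operatorname{div}\Big(\frac{\phi'(|\mathcal Eu|)}{|\mathcal Eu|}\,\mathcal Eu\Big)+\nabla\pi=0,\qquad \operatorname{div}u=0,\tag{1.1}$$

where $\phi$ is a Young function with $r\phi''(r)\simeq\phi'(r)$. The choice $\phi(r)=r^p/p$ gives the *$p$-Stokes system*.

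**Previous results.** With $\nabla u$ in place of $\mathcal Eu$, and without the constraint, all weak solutions are $C^{1,\alpha}$ in every dimension. This is Uhlenbeck's theorem [U], extended to general $\phi$ in [DSV] and, under weaker assumptions, in [O]. Singular minimizers are known for convex integrands that do not depend only on the modulus of the gradient [N, SY, MS].

For (1.1), $C^{1,\alpha}$ regularity holds when $n=2$ [KMS, DKS]. For $n\ge3$ the known results are partial regularity [FS, AM, BF] and Sobolev regularity of $\sqrt{\phi'(|\mathcal Eu|)/|\mathcal Eu|}\,\mathcal Eu$. The latter gives a Calderón–Zygmund theory in a bounded range of exponents [DK]. Cianchi, Giannetti, Passarelli di Napoli and Scheven [CGPS] proved fractional versions for rough data and coefficients. Full regularity for $n\ge3$ is recorded as an open problem in [DKS] and [CGPS]; see also [BD].

**New results.** We give a negative answer.

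**Theorem 1.** *There exist $n_0$ and $p_0$ such that, for every $p\ge p_0$, the $p$-Stokes system in $\mathbb R^{n_0}$ has a weak solution $(u,\pi)\in W^{1,p}_{\rm loc}\times L^{p'}_{\rm loc}$ in which $u$ is homogeneous of degree $1+a$, with*

$$-\frac1{p(p-1)}<a<0,\qquad C^{-1}|X|^a\le|\mathcal Eu(X)|\le|\nabla u(X)|\le C|X|^a .$$

**Theorem 2.** *Let $1<p<\infty$ and let $J$ be any neighbourhood of $1$. There is a Young function $\phi\in C^\infty(0,\infty)$, with $\phi''>0$ and $\phi'(r)=r^{p-1}$ for $r\notin J$, such that (1.1) has a one-homogeneous Lipschitz weak solution in $\mathbb R^6$ whose symmetric gradient is discontinuous at the origin.*

Adding dummy variables and zero components gives singular solutions in all higher dimensions. By convexity, these solutions minimize $\int\phi(|\mathcal Eu|)$ under compactly supported solenoidal perturbations. For $p=2$, the integrand in Theorem 2 is smooth and uniformly convex, with bounded Hessian.

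In Theorem 1, $\nabla u\notin L^q_{\rm loc}$ for $q\ge n_0/|a|$. Hence the $L^q$ theory of [DK] cannot hold for all $q$ in all dimensions, and the planar BMO estimates of [DKS] cannot hold in all dimensions.

We do not compute $n_0$ or $p_0$. The dimensions $n=3,4,5$, the pure power law with $p<2$, and the system without the constraint are not settled here.

**Method.** We use $O(k)\times O(l)$ symmetry, as in [BDG, M]. For Theorem 2 we choose the solution first and the integrand afterwards, as in [N, SY, MS].

For Theorem 1 the integrand is fixed, so we must solve a nonlinear eigenvalue problem for the degree $\beta=(p-1)a$ of the stress $\sigma$. The solution joins a linear straining flow near one axis to its negative near the other. At each axis, the departure from the linear flow is driven by $-\beta\sigma_{\nu\nu}$, where $\nu$ is the radial direction. This quantity is amplified by roughly $p^{l/2}$ at the first axis and $p^{k/2}$ at the second. When $l\gg k$, it must therefore be larger at the second axis. The balance of forces shows that $\sigma_{\nu\nu}$ is also larger there, and so $\beta<0$.

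The slow–fast arguments follow the classical ideas of Tikhonov, and Section 6 is modelled on the passage through a transcritical point (compare [KS]). We prove the estimates we need. Besides Brouwer degree, we use the *unstable manifold theorem* [K]: near an equilibrium of a smooth vector field, hyperbolic or not, the orbits that stay close and converge to it exponentially in backward time form a smooth manifold. This manifold is tangent to the unstable subspace and depends continuously on parameters.

## 2. Reduction to an ODE

Let $n=k+l$ with $k,l\ge3$, and write $X=(X_1,X_2)\in\mathbb R^k\times\mathbb R^l$. Put

$$\tan\theta=\frac{|X_1|}{|X_2|}=e^s,\quad t=\sin^2\theta,\quad\omega=t(1-t),\quad z=nt,\quad\kappa=z-k,\quad m=k-1 .$$

Except on $\phi$, a prime denotes $d/ds=\sqrt\omega\,d/d\theta$. Thus $t'=2\omega$. We call $s=-\infty$ and $s=+\infty$ the *left* and *right poles*.

### The strain

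Let $\nu=X/|X|$, let $e_\theta$ be the unit vector in the $\theta$ direction, and set

$$u=|X|^{1+a}\big(A\nu+\sqrt\omega\,b\,e_\theta\big),\qquad b=b(s),\quad Y=b',\quad A=\frac{\kappa b-Y}{n+a}.$$

Define $Q$ by $2\omega Q=A'+a\omega b$, and put $\chi=Q-b$. Equivalently,

$$b'=Y,\qquad Y'=\kappa Y-2n\omega\chi+a\omega\big((n+a)b-2Q\big).\tag{2.1}$$

The tensor $e=|X|^{-a}\mathcal Eu$ has components

$$e_{\nu\nu}=(1+a)A,\qquad e_{\theta\theta}=A+Y+(1-2t)b,\qquad e_{\nu\theta}=\sqrt\omega\,Q .$$

In the directions tangent to the two spheres, it has the eigenvalues $e_1=A+(1-t)b$ and $e_2=A-tb$, with multiplicities $k-1$ and $l-1$. The choice of $A$ gives $\operatorname{div}u=0$.

Write $g=|e|$. Then $g^2=G+2\omega Q^2$, where $G$ is a positive definite quadratic form in $(b,Y)$ with coefficients depending on $t$. By (2.1),

$$\tfrac12G'=\Theta Q-\Gamma,$$

where $\Theta$ is linear and $\Gamma$ is quadratic in $(b,Y)$. Hence

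$$\tfrac12(g^2)'=2\omega QQ'+P=2\omega Q\chi'+N,\qquad P=\Theta Q-\Gamma+\omega'Q^2,\quad N=P+2\omega QY.\tag{2.2}$$

Put $y=Y/\omega$. In the variables $(t,b,y,\chi)$, each of $t',b',Y'$ is a multiple of $\omega$. So $N/\omega$ is a polynomial in these variables, with coefficients smooth in $a$. For $a=0$, expanding $|e|^2$ and differentiating gives

$$g^2=\frac{kl}{n}b^2+2\Big(\frac ln-t\Big)bY+\frac{n-1}{n}Y^2+2\omega(Q^2-b^2),\tag{2.3}$$

$$N=(\kappa+1-2t)Y^2+\omega\Big[(n-2)Y(b-2\chi)-2\big(l-2-(n-4)t\big)b\chi+2(1-2t)\chi^2\Big].\tag{2.4}$$

### The stress

Let $\sigma=|X|^\beta(\mu e-\pi_0I)$, where $\mu>0$ and $\pi_0$ are functions of $s$. On the unit sphere, $\operatorname{div}\sigma=0$ reads

$$\partial_\theta\sigma_{\nu\theta}+\big((k-1)\cot\theta-(l-1)\tan\theta\big)\sigma_{\nu\theta}+n\mu e_{\nu\nu}+\beta\sigma_{\nu\nu}=0,$$

$$\partial_\theta\sigma_{\theta\theta}+(n+\beta)\sigma_{\nu\theta}+\mu\big[(k-1)\cot\theta\,(e_{\theta\theta}-e_1)-(l-1)\tan\theta\,(e_{\theta\theta}-e_2)\big]=0.$$

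With $c=-\beta\sigma_{\nu\nu}$, these equations become

$$(\mu Q)'=\mu L+c,\qquad L=\kappa Q-n(1+a)A,\tag{2.5}$$

$$\sigma_{\theta\theta}'=-\mu T,\qquad T=(n+\beta)\omega Q-(n-2)\omega b-(\kappa+1-2t)Y.\tag{2.6}$$

If $a=0$, then $L=\kappa\chi+Y$. If $\beta=0$, any constant $c$ is allowed in (2.5), provided we use the pressure $\pi_0+c\log|X|$. In that case (2.6) merely determines $\pi_0$.

*The axes are removable.* Suppose that $b,y,Q,\mu,\pi_0$ are bounded on $\mathbb R$ and $-1<a,\beta\le0$. Since $u=|X|^a(e_1X_1,e_2X_2)$ and $e_i'=O(\omega)$, we have $|\nabla u|\le C|X|^a$. Cutting off a test function at distance $d$ from $\{X_1=0\}\cup\{X_2=0\}$ produces an error $O(d^{\min(k,l)-1+\beta}|\log d|)\to0$. So the equations hold weakly in $\mathbb R^n$.

### The power law

Let $\varepsilon=1/(p-2)$, $a=\beta/(p-1)$ and $v=\mu'/\mu$. The relation $\mu=\text{const}\cdot g^{p-2}$ is equivalent to $\varepsilon g^2v=\frac12(g^2)'$. Together with (2.2), (2.5) and (2.6), it gives

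$$\begin{aligned}(\varepsilon g^2+2\omega Q^2)\,Q'&=\varepsilon g^2(L+c/\mu)-QP,\\ (\varepsilon g^2+2\omega Q^2)\,v&=2\omega Q(L+c/\mu)+P,\\ c'&=\beta\big[(\mu D)'+\mu T\big],\qquad D=e_{\theta\theta}-e_{\nu\nu}.\end{aligned}\tag{2.7}$$

We call (2.1), (2.7) the *full system*. It is a smooth ODE for $(b,Y,Q,\mu,c)$ wherever $g,\mu>0$, also when $\beta=0$. When $\beta\ne0$, we recover the stress from $\sigma_{\nu\nu}=-c/\beta$. The system is invariant under

$$(b,Y,Q,\mu,c)\mapsto(\alpha_1b,\ \alpha_1Y,\ \alpha_1Q,\ \alpha_2\mu,\ \alpha_1\alpha_2c),\qquad\alpha_1,\alpha_2>0.\tag{2.8}$$

We abbreviate $\Lambda=2\omega Q^2/(\varepsilon g^2+2\omega Q^2)$.

The *limit system* is obtained by setting $\varepsilon=a=\beta=c=0$. It is smooth where $Q\ne0$, and it conserves $g$. For its solutions we define the stress by (2.6), up to an additive constant.

For both systems put

$$\Sigma=\sigma_{\theta\theta}+t\mu Q=\sigma_{\nu\nu}+\mu(D+tQ).\tag{2.9}$$

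For the limit system, (2.5) and (2.6) give

$$(\mu Q)'=\mu(\kappa\chi+Y),\qquad\Sigma'=\mu\big[(z-m-t)Y+(t\kappa-(n-2)\omega)\chi\big].\tag{2.10}$$

## 3. Proof of Theorem 2

Take $k=l=3$ and $a=\beta=0$. With $h=\tanh s$ we have $\kappa=3h$ and $\omega=(1-h^2)/4$. Let $w/\omega$ be a smooth function of $t\in[0,1]$, and set $b=1-\eta\int_{-\infty}^sw$ with $\eta>0$ small. By (2.1),

$$\chi=\eta\,\frac{w'-3hw}{12\omega},\qquad\chi'-\kappa\chi=\eta U,\qquad U=\frac{w''-4hw'+(6h^2-3)w}{12\omega}.$$

These functions, and $g$, are smooth in $t\in[0,1]$. Let $U_0,U_1$ be the values of $U$ at $t=0,1$. With $c=\eta$, equation (2.5) becomes

$$2\omega Q\,\partial_t\mu=\eta(1-U\mu).\tag{3.1}$$

From (2.2)–(2.4) we obtain, uniformly on $[0,1]$,

$$\partial_t\log g=-\eta\,\frac{9w-w''}{18\omega}+O(\eta^2).\tag{3.2}$$

**Step 1: choice of $w$.** Put $\mathcal Pw=\frac{2+h^2}3w''-4hw'+3h^2w$. We construct $w$, even in $s$, such that

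$$U_0=U_1>0,\qquad\inf\frac{9w-w''}{\omega}>0,\qquad\inf\frac{\mathcal Pw-12U_0\omega}{\omega^2}>0.\tag{3.3}$$

Let $w_0=\exp(-\int_0^s\psi)$ with $\psi$ odd. Then

$$w_0''/w_0=\psi^2-\psi',\qquad\mathcal Pw_0/w_0=\tfrac{2+h^2}3(\psi^2-\psi')+4h\psi+3h^2 .$$

For $\psi=\frac52h^5$, the first expression is at most $25/4$. The second is at least $h^2(3-\frac{25}2h^2+\frac{45}2h^4)\ge h^2$. Replacing $\psi$ by $\frac52h^5-\gamma h$ changes the second expression by $\frac23\gamma+O(\gamma h^2)$. For a small fixed $\gamma>0$ we therefore have

$$w_0''\le7w_0,\qquad\mathcal Pw_0\ge\tfrac\gamma2w_0,\qquad w_0=o(\omega)\ \text{ at the poles.}$$

Beyond a large $s_1$, modify $\psi$ smoothly so that it increases with slope at most $1$ and eventually equals $4$. Keep $\psi$ odd. Then $w_0$ is a multiple of $e^{-4|s|}$ near the poles, so $w_0/\omega$ is smooth on $[0,1]$ and vanishes at both ends. For every large $s_1$ we still have

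$$\mathcal Pw_0\ge\tfrac\gamma2w_0\ge\tfrac\gamma2e^{-4|s|}\ge\tfrac\gamma2\omega^2.$$

Direct calculation gives $9\omega-\omega''\ge5\omega$ and $\mathcal P\omega-15\omega=O(\omega^2)$. Take $w=w_0+\delta\omega$, for which $U_0=U_1=5\delta/4$. The last condition in (3.3) holds for a small $\delta>0$ independent of $s_1$. Now take $s_1$ so large that $|9w_0-w_0''|\le\delta\omega$ for $|s|\ge s_1$. The middle condition follows.

**Step 2: the viscosity.** Replace $w$ by $w+\tau t\omega$ with $\tau$ small. This leaves $U_0$ unchanged and adds $5\tau/4$ to $U_1$.

For $j=0,1$, put $x=|t-j|\in[0,\frac12]$ and substitute $\mu=1/U_j+\eta x\tilde\mu$ in (3.1). The result has the form $x\,\partial_x\tilde\mu+(1+\eta f_1)\tilde\mu=f_2$, with $f_1,f_2$ smooth in $(x,\eta,\tau)$. An integrating factor gives a unique bounded solution, which is smooth in $(x,\eta,\tau)$.

At $t=\frac12$, the two resulting values of $\mu$ differ by $1/U_0-1/U_1+O(\eta)$. By the implicit function theorem they agree for some $\tau=O(\eta)$. We obtain a positive solution $\mu\in C^\infty[0,1]$ of (3.1), with

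$$\partial_t\log\mu=\eta\,\frac{U_0-U}{2\omega}+O(\eta^2),$$

where $U$ is evaluated at $\tau=0$. Adding (3.2) gives

$$\partial_t\log(\mu g)=-\eta\,\frac{\mathcal Pw-12U_0\omega}{24\omega^2}+O(\eta^2).$$

**Step 3: the integrand.** By (3.3), for small $\eta$ both $\partial_tg$ and $\partial_t(\mu g)$ are strictly negative on $[0,1]$. Rescale as in (2.8) so that $g=\mu=1$ at $t=\frac12$. The formula

$$\phi'(g(t))=\mu(t)g(t)$$

defines a smooth function with positive derivative, whose graph lies within $O(\eta)$ of $(1,1)$. For small $\eta$ it extends to a smooth function with positive derivative that equals $r^{p-1}$ outside $J$.

Equation (2.6) gives a bounded $\pi_0$, since $T=O(\omega)$. By Section 2, $u$ is a Lipschitz weak solution of (1.1). The function $|\mathcal Eu|=g$ is zero-homogeneous and nonconstant, hence discontinuous at the origin. ∎

## 4. Solutions leaving a pole

We turn to Theorem 1. In this section $k,l\ge7$ are fixed, $p$ is large, and $C$ depends only on $k,l$. Let

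$$\mathcal R=\{(c_0,\beta):\ |c_0|\le p^{-5/4},\ -1/p\le\beta\le0\}.$$

Fix any sufficiently small $\lambda_0>0$ and any $s_0$ with $e^{2s_0}\le\lambda_0$.

In the variables $(t,b,y,\chi,\mu,c)$, the full system is autonomous and smooth across $t=0$. Where $t,|\chi|\le2\lambda_0$ and $|b-1|,|y|\le\frac12$, equations (2.1), (2.4) and (2.7) give

$$\begin{aligned}y'&=-(k+2)y-2n\chi+R_1,\\ \chi'&=(1-\Lambda)(c/\mu-k\chi)+\Lambda(l-2)\chi+R_2,\end{aligned}\qquad|R_i|\le C\lambda_0(|y|+|\chi|)+C|a|,\tag{4.1}$$

$$|v|\le C\Lambda\big(|y|+|\chi|+|c|/\mu+|a|\big),\qquad|c'|\le C|\beta|\mu(|v|+t).\tag{4.2}$$

In this region $\Lambda\simeq pt/(1+pt)$ and $1-\Lambda\simeq1/(1+pt)$.

For $(c_0,\beta)\in\mathcal R$ there is an equilibrium with

$$t=0,\quad b=\mu=1,\quad c=c_0,\quad\chi=\frac{c_0}k+O(|a|),\quad y=-\frac{2nc_0}{k(k+2)}+O(|a|).$$

Its eigenvalues are $2,0,0,0,-k,-k-2$. We call the branch of its unstable manifold in $t>0$ the *left solution*. It depends continuously on $(c_0,\beta)$.

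Put $\Psi(s)=\lambda_0e^{s-s_0}+1/p$. Let $\tau$ be the first $s\le s_0$ at which $|\chi|=\Psi$, and let $\tau=s_0$ if there is none. Define

$$F_-(c_0,\beta)=\chi(\tau)/\Psi(\tau)\in[-1,1].$$

The limit system is also smooth near $(t,b,y,\chi,\mu)=(0,1,0,0,1)$, where its eigenvalues are $2,\ l-2,\ 0,\ 0,\ -k-2$. Its local unstable manifold is a graph over $(t,\chi)$. For $0\le\lambda\le1$, let $Z^-_\lambda$ be the solution on this manifold with $\chi(s_0)=\lambda\lambda_0$, continued as long as $Q\ne0$. We normalize its stress by $\sigma_{\nu\nu}(-\infty)=0$. The solution $Z_0^-$ is the linear flow $b\equiv1$.

**Lemma 3.**

1. *For large $p$, the function $F_-$ is continuous on $\mathcal R$, and $F_-(\pm p^{-5/4},\beta)=\pm1$.*
2. *Suppose $p\to\infty$ and $F_-(c_0,\beta)\to\lambda\in(0,1)$. Then the left solutions converge to $Z^-_\lambda$, with $c=O(1/p)$, uniformly on compact subintervals of its domain. If $\beta=-1/p$, the stresses converge as well.*
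3. *If $\beta=0$ and $F_-$ lies in a fixed compact subset of $(0,1)$, then $p^{-l}\le c_0\le p^{-l/4}$ for large $p$.*

*Proof.* **A priori bounds.** Work on $(-\infty,\tau]$, as long as (4.1) applies and $|c|/\mu\le1/p$. The first equation of (4.1) gives $|y|\le C\Psi$, and hence $|b-1|\le Ct$. Since $\int_{-\infty}^{\tau}\Lambda\le C\log p$, (4.2) gives

$$|\log\mu|\le Cd(s),\qquad|c-c_0|\le C|\beta|\,d(s),\qquad d(s)=\lambda_0e^{s-s_0}+\frac{\log p}p.\tag{4.3}$$

For small $\lambda_0$ and large $p$, these bounds strictly improve the assumed ones. They therefore hold up to $\tau$.

By (4.3), $(1-\Lambda)|c-c_0|=O(|\beta|p^{-1/2})$, with a constant that may depend on $s_0$. So we may replace $c$ by $c_0$ in (4.1), if we replace $C|a|$ by $O(|\beta|p^{-1/2})$.

**Continuity.** Where $pt$ is small, (4.1) is a small perturbation of an exponentially stable linear system. From there to $pt=M$, for any fixed $M$, the $s$-interval has bounded length. Hence

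$$|y|+|\chi|=O(|c_0|+|\beta|p^{-1/2})=o(1/p)\qquad\text{for }pt\le M.\tag{4.4}$$

In particular $|\chi|<\Psi$ there. If $M$ is large, $pt\ge M$ and $|\chi|=\Psi$, then (4.1) gives $|\chi|'\ge2\Psi>\Psi'$. Every exit is thus transversal, so $\tau$ and $F_-$ are continuous.

**Amplification.** Suppose $c_0\ne0$ and $|\beta|\le p^{1/4}|c_0|$. Put $\xi=\chi/c_0$ and $\zeta=y/c_0$. After division by $c_0$, the additive errors in (4.1) are $O(p^{-1/4})$.

The pair $(\xi,\zeta)$ starts in the interior of the region

$$\xi\ge\frac1{4k},\qquad|\zeta|\le2n\xi,$$

and cannot leave it. Indeed, $\xi'>0$ on the side $\xi=1/(4k)$, while on the other sides $|\zeta|'/|\zeta|<-k-\frac12<\xi'/\xi$. In this region,

$$|\xi'/\xi-(l-2)|\le\tfrac12+C(1-\Lambda).$$

At $t=1/p$ we have $\xi\simeq1$, by (4.4). The interval from that point to $s_0$ has length $\frac12\log p+O(1)$, and the integral of $1-\Lambda$ over it is bounded. So if $\tau=s_0$, then

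$$p^{(l-3)/2}\le\chi(s_0)/c_0\le p^{(l-1)/2}.$$

For $c_0=\pm p^{-5/4}$ this contradicts $|\chi|\le\Psi$. Thus $\tau<s_0$ and $F_-=\pm1$, which completes (1). For $\beta=0$ the same estimate proves (3), since $c_0=0$ would give $\chi\equiv0$.

**Convergence.** In (2) we have $\tau=s_0$ for large $p$. The a priori bounds give subsequential limits on $(-\infty,s_0]$. Each limit solves the limit system, stays within $C\lambda_0e^{s-s_0}$ of the equilibrium, and has $\chi(s_0)=\lambda\lambda_0$. It is therefore $Z^-_\lambda$. Continuous dependence extends the convergence beyond $s_0$.

If $\beta=-1/p$, then $|\sigma_{\nu\nu}|=p|c|\le p^{-1/4}+Cd(s)$ by (4.3). The limiting stress thus has the required normalization. ∎

Exchanging the two factors of $\mathbb R^n$ acts by

$$(k,l,s,b,Y,Q,\mu,c)\mapsto(l,k,-s,-b,Y,-Q,\mu,c).$$

This gives *right solutions* with $(b,\mu,c)\to(-1,1,c_0)$ at $s=+\infty$, a function $F_+$, and limit solutions $Z^+_\lambda$ with $\chi(-s_0)=-\lambda\lambda_0$. Lemma 3 holds for them, with $p^{-k}\le c_0\le p^{-k/4}$ in (3). By (2.9),

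$$\Sigma(-\infty)=1\ \text{ on }Z^-_\lambda,\qquad\Sigma(+\infty)=0\ \text{ on }Z^+_\lambda.$$

## 5. The limit system for large $l$

From now on $k=1001$, so $m=1000$. Put

$$E=b+Y,\qquad\rho=b/E,\qquad Q_0=\Gamma/\Theta .$$

For $a=0$, the coefficients of $G,\Theta,\Gamma$ are polynomials in $z$ and $1/n$. At $1/n=0$, equations (2.1) and (2.3) give $z'=2z$, $Y'=\kappa Y-2z\chi$, and

$$G=mb^2+E^2,\qquad\Theta=-2zE,\qquad\Gamma=mY^2-zE(E+b).\tag{5.1}$$

### Model curves

At $1/n=0$, impose $Q=Q_0$, $G=k$ and $E<0$. Then (2.1) and (2.10) reduce to

$$z'=2z,\qquad\rho'=(1-\rho)(1+m\rho^2),\qquad E=-\sqrt{\frac k{1+m\rho^2}},\qquad Y=(1-\rho)E,\tag{5.2}$$

$$Q=\frac E2\Big(1+\rho-\frac{m(1-\rho)^2}z\Big),\qquad\chi=\frac Y2\Big(1-\frac{m(1-\rho)}z\Big),\tag{5.3}$$

$$(\mu Q)'=\mu(\kappa\chi+Y),\qquad\Sigma'=\tfrac12\mu|Y|\big(m(1+\rho)-z\big).\tag{5.4}$$

Here $\rho<1$, so $Y<0$. Also $Y'=-(1+m\rho)Y$.

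For $r\in[\frac14,\frac23]$, consider the solution of (5.2) through the *turning point*

$$\rho=r,\qquad z=z_r:=\frac{m(1-r)^2}{1+r}\in\Big[\frac m{15},\frac{9m}{20}\Big].$$

Both $z$ and $\rho$ increase, so $Q$ is positive before this point and negative after it.

* The *left arc* runs from $\rho=-1$ to the turning point. It starts at a value $z=z_-(r)>0$, where $b=1$ and $E=-1$. We solve (5.4) on it with initial values $\mu Q=\Sigma=1$.
* The *right arc* runs from the turning point to $z=\infty$, where $\rho\to1$. We solve (5.4) on it with $\mu Q\to-1$ and $\Sigma\to0$ at infinity.

The function $z_-(r)$ is continuous and strictly decreasing.

At the turning point, (5.2) and (5.3) give $Q_0'=-B$ and $L=-KB$, where

$$B=\frac{|E|}2\big(5+3r+mr^2(3+r)\big)>0,\qquad K(r)=\frac{2+2mr^2(3-r)/(1+r)}{5+3r+mr^2(3+r)}.$$

Since $mr^2(3+r)>200$, the number $K(r)$ lies between $\frac{200}{207}K_*(r)$ and $K_*(r)$, where $K_*(r)=\frac{2(3-r)}{(1+r)(3+r)}$ is decreasing. Hence

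$$0.7<K<1.4\ \text{ on }[\tfrac14,\tfrac23],\qquad K(\tfrac13)>1.1,\qquad K(\tfrac12)<0.96.\tag{5.5}$$

The next lemma will determine the sign of $\beta$.

**Lemma 4.** *For $r\in[\frac13,\frac12]$, we have $\Sigma\ge31/32$ on the left arc. For $r\in[\frac14,\frac23]$, we have $\Sigma<0$ on the part $z\le2m/3$ of the right arc.*

*Proof.* On the left arc, $z\le m/3$ and $\rho\le\frac12$. Thus $\chi>0$, $\kappa<0$ and $Y<0$, so $\mu Q\le1$. The function $\Sigma$ can decrease only where $\rho<-\frac23$. There $2Q/|E|\ge\frac{25}3-\frac13=8$, and so

$$-\frac{d\Sigma}{d\rho}\le\frac{|E|}{2Q}\cdot\frac{m/3}{1+m\rho^2}\le\frac3{32}.$$

The total decrease is at most $1/32$.

On the right arc, $(\log(1-\rho))'\le-62$, so $1-\rho\le(450/z)^{31}$. Let $s_2$ correspond to $z=2m/3$. For $s\ge s_2$ we obtain

$$z(1-\rho)\le10^{-2}e^{-60(s-s_2)}.$$

On this range, (5.2)–(5.4) give $|\chi|\le|Y|$, $|Q+1|\le10^{-2}$ and $|(\log|\mu Q|)'|\le2z(1-\rho)$. Therefore $0.9\le\mu\le1.1$.

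Since $|Y|'\le-250|Y|$ and $z'=2z$, integration by parts gives

$$\int_{s_2}^\infty z|Y|\le\frac{2m}3\int_{s_2}^\infty|Y|+\frac2{250}\int_{s_2}^\infty z|Y|.$$

It follows that

$$-2\Sigma(s_2)\ge m\Big(0.9-1.1\cdot\frac{250}{248}\cdot\frac23\Big)\int_{s_2}^\infty|Y|>0.$$

Finally, $\Sigma'>0$ between the turning point and $s_2$. ∎

### Convergence to the model

**Lemma 5.** *For every large $l$ one can choose $\lambda_0$, $s_0$, compact intervals $I_\pm\subset(0,1)$, and continuous maps*

$$r_-:I_-\to[\tfrac13,\tfrac12],\qquad r_+:I_+\to[\tfrac14,\tfrac23],$$

*each taking the two endpoints onto the two endpoints, with the following property. If $l\to\infty$ and $r_\pm(\lambda)\to r$, then $(b,Y,Q,\mu,\Sigma)$ on $Z^\pm_\lambda$ converges to the corresponding model arc. The convergence is locally uniform in $z\in(z_-(r),z_r)$ for $Z^-_\lambda$, and in $z\in(z_r,\infty)$ for $Z^+_\lambda$.*

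*Proof.* All implicit constants in this proof are independent of $l$.

**Step 1: invariant cones.** Put $W=Y'+kY$, so that $2(1-t)\chi=Y-W/z$. By (2.4), the equation $2\omega Q\chi'=-N$ is equivalent to

$$QW'=lbW+(n-2)YW-nmY^2+\chi\big[(z+1-2t)W-mzY\big].$$

We have $z\le n\le2l$. Hence there is a small $\delta_0>0$, depending only on $k$, such that

$$Y'=W-kY,\qquad|W'-lW|\le\tfrac l4\max(|Y|,|W|)$$

in the region $\mathcal V=\{\,||b|-1|\le\frac12,\ |Y|,|\chi|\le2\delta_0\}$. Take $\lambda_0$ so small, depending on $l$, that the pieces of $Z_\lambda^\pm$ between the pole and $\mp s_0$ have $|y|$ and $|\chi|$ much smaller than $\delta_0$.

For $\lambda>0$, uniqueness shows that $(Y,W)$ never vanishes. Within $\mathcal V$, the cone $|W|\ge|Y|$ is forward invariant, and $|W|'\ge\frac34l|W|$ in it. Outside this cone, $|Y|'\le-m|Y|$. Since $(Y,W)\to0$ at the relevant pole, we conclude that

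$$|W|\ge|Y|\ \text{ on }Z^-_\lambda,\qquad|W|<|Y|\ \text{ on }Z^+_\lambda,$$

from the pole until the solution leaves $\mathcal V$.

**Step 2: departure on the left.** On this part of $Z^-_\lambda$, we have $|Y|\le\int_{-\infty}^s|W|\le2|W|/l$. So for $z\le k$,

$$\chi=-\frac W{2z}\big(1+O(1/l)\big).$$

Thus $-W/z$ is positive and grows at exponential rate at least $l/2$. Let $z_d(\lambda)$ be the value of $z$ at which it reaches $\delta_0$, with $z_d=k$ if this has not happened earlier. Up to $z_d$ the solution stays in $\mathcal V$, and by (2.10) the quantities $b-1$, $Y$, $\mu Q-1$ and $\Sigma-1$ are $O(1/l)$.

The function $z_d$ is continuous and equals $k$ for small $\lambda$. By decreasing $s_0$, we can make $z_d(\frac12)$ as small as we wish. So some compact interval $I_-$ is mapped by $z_d$ onto $[z_-(\frac12),z_-(\frac13)]$, endpoints onto endpoints. Define $r_-$ by $z_-(r_-(\lambda))=z_d(\lambda)$.

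**Step 3: the jump.** For $z$ in a compact subset of $(0,\infty)$, conservation of $g^2=kl/n$ bounds $b$, $Y$ and $Q/\sqrt l$. As long as $|Q|$ is also bounded below, (2.1), (2.2) and (5.1) give

$$E'=-2zQ+O(1),\qquad Q'=n\Big[E+\frac{mY^2-zE(E+b)}{2zQ}+o(1)\Big].\tag{5.6}$$

At $z_d$ we have $Q=1+\delta_0/2+o(1)$. While $(b,E)=(1,1)+o(1)$, the bracket equals $1-1/Q+o(1)$. So $Q$ crosses $l^{1/4}$ within time $O(l^{-3/4})$, during which $b$ and $E$ change by $O(l^{-1/2})$.

While $Q\ge l^{1/4}$, we have $E'\le-zl^{1/4}$. Since $E$ is bounded, this phase ends within time $O(l^{-1/4})$. At its end, $b=1+o(1)$ and $\omega Q^2=o(1)$, so conservation of $g$ gives $E^2=1+o(1)$. Also $Q'\le0$ there, so (5.6) forces $E=-1+o(1)$.

The bracket now equals $-1+2m/(zQ)+o(1)$. Hence $Q$ falls to $4m/z$ within time $O(l^{-3/4})$, while $b$ and $E$ change by $o(1)$.

Throughout these three phases $Q\ge1$. By (2.10), $(\log\mu Q)'$ and $\Sigma'$ are bounded. After a total time $o(1)$, therefore, $Q$ is bounded and

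$$(b,E,\mu Q,\Sigma)=(1,-1,1,1)+o(1).$$

**Step 4: slow motion.** On compact sets where $E<0$ and $Q\ne0$, (5.6) reads

$$Q'=n\big[\,|E|(Q_0-Q)/Q+o(1)\big].\tag{5.7}$$

On such sets $Q_0'=O(1)$, because $Q_0$ depends only on $(z,b,Y)$.

As long as $Q_0$ has a positive lower bound, (5.7) drives $Q$ into any prescribed neighbourhood of $Q_0$ in time $O(1/l)$ and keeps it there. We may thus pass to the limit in (2.1) and (2.10) with $Q=Q_0$. The limit solves the model equations with the initial data of the left arc. This proves convergence on compact subsets of $(z_-(r),z_r)$.

**Step 5: the right side.** On $Z^+_\lambda$, in $\mathcal V$ and for $z\ge1$, Step 1 shows that $Y$ has the sign of $\chi$, which is negative. It also shows that

$$|\chi|\le H:=\frac{|Y|}{1-t},\qquad H'\le-(m-2)H .$$

Going backward from the pole, the solution thus stays in $\mathcal V$ until $H=\delta_0$ or $z=1$. Call this point $s_d$, and let $z_d(\lambda)$ be the corresponding value of $z$. The function $z_d$ is continuous and equals $1$ for small $\lambda$. By decreasing $s_0$, we can arrange $z_d(\frac12)>n/2$.

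Let $z_+(r)$ be the value of $z$ at which $|Y|=\delta_0$ on the right arc. By (5.2), it is continuous and strictly decreasing in $r$. Choose $I_+$ as in Step 2, and define $r_+$ by $z_+(r_+(\lambda))=z_d(\lambda)$.

For $s\ge s_d$ we have

$$|Y|+|\chi|\le2\delta_0e^{-(m-2)(s-s_d)},\qquad z\le z_de^{2(s-s_d)}.$$

By (2.10), $\mu Q+1$ and $\Sigma$ tend to zero as $s-s_d\to\infty$, uniformly in $l$.

When $Q,Q_0<0$, equation (5.7) drives $Q$ toward $Q_0$ in backward time. Apply Step 4 backward, starting from arbitrarily large fixed values of $z$. Every subsequential limit solves the model equations, has $Y=-\delta_0$ at $z_+(r)$, and satisfies $\mu Q\to-1$ and $\Sigma\to0$ at infinity. It is therefore the right arc. ∎

## 6. Reaching the turning point

We return to the full system. Fix a small $\delta>0$, then a large $l$, and finally let $p$ be large. Constants in $O(\delta)$ are independent of $l$ and $p$.

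Call a left or right solution *admissible* if $F_\pm(c_0,\beta)\in I_\pm$, and in that case put $r=r_\pm(F_\pm(c_0,\beta))$. Here and below, the upper sign refers to right solutions.

By Lemmas 3 and 5 and compactness, every admissible solution reaches $z=z_r\pm\delta$. At that point $c=O(1/p)$, and $(b,Y,Q,\mu)$ is as close as we wish to its model value, uniformly over admissible solutions. The same holds for $\Sigma$ if $\beta=-1/p$.

**Lemma 6.** *An admissible solution continues from $z_r\pm\delta$, away from its pole, to a first zero of $Q+Q_0$. The data at this endpoint depend continuously on $(c_0,\beta)$ and satisfy:*

1. *$(z,b,Y,Q)$ is within $O(\delta)$ of the model turning point;*
2. *$p^{-1/3}\le\mu\le p^{1/3}$;*
3. *$\pm Q>0$ if $K(r)\ge1.02$, and $\pm Q<0$ if $K(r)\le0.98$;*
4. *$\pm\Sigma<0$ if $\beta=-1/p$.*

*Proof.* Assume provisionally that $|c|/\mu\le\delta$. Within $O(\delta)$ of the turning point, we have $\Theta\simeq1$, $g\simeq1$, $\omega\simeq1/l$, and

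$$Q_0'=-B+O(\delta),\qquad\frac{(\mu Q)'}\mu=L+\frac c\mu=-KB+O(\delta).\tag{6.1}$$

By (2.7),

$$Q'=\Lambda\Big[\frac\Theta{2\omega}\Big(\frac{Q_0}Q-1\Big)+O(\delta)\Big]+(1-\Lambda)\big[-KB+O(\delta)\big],\tag{6.2}$$

where the first term is zero when $Q=0$. These relations keep their form under $(s,Q,Q_0)\mapsto(-s,-Q,-Q_0)$. It therefore suffices to prove (1)–(3) for left solutions. Initially $Q_0\simeq\delta$ and $|Q/Q_0-1|<0.01$.

**Position.** Consider the region $Q+Q_0\ge0$. By (6.2), $Q'<0$ there whenever $Q\ge2Q_0$ or $Q=-Q_0$. Thus $\max(Q,2Q_0)$ decreases, and this quantity bounds both $|Q|$ and $|Q_0|$. Since $Q_0'\le-B/2$, the solution reaches $Q+Q_0=0$ within time $O(\delta)$, and it does so transversally. This gives (1) and the continuity of the endpoint data.

**Viscosity.** Suppose $Q_0\ge M\sqrt\varepsilon$ and $|Q/Q_0-1|=0.01$. Then $l\Lambda\gtrsim\min(l,M^2)$. For a large fixed $M$ and large $l$, the first term of (6.2) dominates and pushes $Q/Q_0$ toward $1$.

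So $|Q/Q_0-1|<0.01$ as long as $Q_0\ge M\sqrt\varepsilon$. On this stretch, (5.5) and (6.1) give

$$\frac12\le\frac{d\log(\mu Q)}{d\log Q_0}\le\frac32.$$

Hence $Q_0^{1/2}\lesssim\mu\lesssim Q_0^{-1/2}$, with constants independent of $p$.

On the remaining stretch, $Q$, $Q_0$ and the length of the interval are all $O(\sqrt\varepsilon)$. By (2.7), $v=O(1/\sqrt\varepsilon)$ there, so $\log\mu$ changes by $O(1)$. Thus $p^{-1/4}\lesssim\mu\lesssim p^{1/4}$ throughout, which gives (2).

Integrating the last equation of (2.7) now gives $c=O(p^{-3/4})$, and so $c/\mu=O(p^{-1/2})$. By continuation, this justifies the provisional assumption.

**Sign of $Q$.** Suppose $K\ge1.02$. At any point with $Q=1.01\,Q_0\ge0$, (6.1) and (6.2) give $Q'<1.01\,Q_0'$. So the strict inequality $Q<1.01\,Q_0$ persists up to and including the endpoint. There $Q_0=-Q$, and hence $Q<0$.

If $K\le0.98$, the inequality $Q>0.99\,Q_0$ persists in the same way, and $Q>0$ at the endpoint.

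**Sign of $\Sigma$.** Let $\beta=-1/p$. For both left and right solutions, on the stretch under consideration,

$$\Sigma'/\mu=\tfrac12|Y|\big(m(1+r)-z_r\big)+O(\delta)>0.$$

By Lemma 4, a left solution enters this stretch with $\Sigma>0$, and it is followed forward. A right solution enters with $\Sigma<0$, and it is followed backward. Both signs are preserved. ∎

## 7. Proof of Theorem 1

We use a triangular form of the Poincaré–Miranda theorem.

**Lemma 7.** *Let $\Phi:[-1,1]^d\to\mathbb R^d$ be continuous. Suppose that, for each $i$, we have $x_i\Phi_i(x)>0$ whenever $|x_i|=1$ and $\Phi_1(x)=\dots=\Phi_{i-1}(x)=0$. Then $\Phi$ has an interior zero.*

*Proof.* Deform $\Phi_d$ linearly to $x_d$, then $\Phi_{d-1}$ to $x_{d-1}$, and so on. While $\Phi_i$ is being deformed, any zero has $x_j=0$ for $j>i$. By the hypothesis, it also has $|x_j|<1$ for $j\le i$. No zero meets the boundary, so $\Phi$ has degree one. ∎

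Take $l>4(k+1)$, large enough for Section 6, and let $p$ be large. Consider the box

$$(c_-,c_+,\lambda_+,\lambda_-,\beta)\in[-p^{-5/4},p^{-5/4}]^2\times I_+\times I_-\times[-1/p,0].$$

Write $[f]_\pm$ for the value of $f$ at the endpoint of the solution with parameters $(c_\pm,\beta)$. The functions $[\rho]_\pm$, $[Q/|E|]_\pm$ and $[c/(\mu|E|)]_\pm$ are continuous on the compact sets $F_\pm^{-1}(I_\pm)$. Extend them continuously to $\mathcal R$ by Tietze's theorem, and define

$$\Phi_1=F_-(c_-,\beta)-\lambda_-,\qquad\Phi_2=F_+(c_+,\beta)-\lambda_+,\qquad\Phi_3=[\rho]_+-[\rho]_-,$$

$$\Phi_4=\Big[\frac Q{|E|}\Big]_+-\Big[\frac Q{|E|}\Big]_-,\qquad\Phi_5=\Big[\frac c{\mu|E|}\Big]_+-\Big[\frac c{\mu|E|}\Big]_-.$$

We check that each $\Phi_i$ has opposite strict signs on the two $i$-th faces, wherever the preceding components vanish.

**The faces of $c_-$ and $c_+$.** Here the claim is Lemma 3(1). Once $\Phi_1=\Phi_2=0$, both solutions are admissible, so Lemma 6 applies.

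**The faces of $\lambda_+$.** Here $r_+=\frac14$ or $r_+=\frac23$, while $r_-\in[\frac13,\frac12]$. Since $\Phi_3=r_+-r_-+O(\delta)$, the signs are opposite.

**The faces of $\lambda_-$.** Here $r_-=\frac13$ or $r_-=\frac12$, and $\Phi_3=0$ gives $r_+=r_-+O(\delta)$. By (5.5) and Lemma 6(3), $\Phi_4>0$ in the first case and $\Phi_4<0$ in the second.

**The faces of $\beta$.** Suppose $\Phi_1=\dots=\Phi_4=0$. The two endpoints have the same values of $\rho$ and of $Q_0/|E|=-Q/|E|$. Now $Q_0/|E|$ is a function of $(z,\rho)$ that is $C^1$-close, on the relevant compact set, to

$$\tfrac12\big(m(1-\rho)^2/z-1-\rho\big).$$

It is therefore strictly decreasing in $z$. So the two endpoints have the same $z$, and their vectors $(b,Y,Q)$ are positive multiples of each other.

If $\beta=0$, then $c$ is constant along each solution. Lemma 3(3) gives $c_+\ge p^{-k}$ and $c_-\le p^{-l/4}$. Since $l/4>k+1$, Lemma 6(1) and (2) give $\Phi_5>0$ for large $p$.

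If $\beta=-1/p$, then $pc=\sigma_{\nu\nu}=\Sigma-\mu(D+tQ)$. The quantity $(D+tQ)/|E|$ is the same at both endpoints. By Lemma 6(4),

$$p\,\Phi_5=\Big[\frac\Sigma{\mu|E|}\Big]_+-\Big[\frac\Sigma{\mu|E|}\Big]_-<0.$$

**Conclusion.** After an affine change of each coordinate, Lemma 7 gives a zero of $\Phi$ with

$$-1/p<\beta<0.$$

At this zero, a rescaling (2.8) of the right solution agrees with the left solution in all five variables at their common endpoint. We obtain a solution of the full system on all of $\mathbb R$.

The functions $b,y,Q,\mu,c$ have finite limits at both poles, and $g$ is bounded above and below by positive constants. After one more rescaling, $\mu=g^{p-2}$. Since $\beta\ne0$, the formula $\pi_0=\mu e_{\nu\nu}+c/\beta$ defines a bounded function for which (2.5) and (2.6) hold.

By Section 2, $u$ and $\pi=|X|^\beta\pi_0$ solve the $p$-Stokes system weakly in $\mathbb R^{k+l}$. They belong to $W^{1,p}_{\rm loc}$ and $L^{p'}_{\rm loc}$, because $ap=\beta p'>-1$. Finally,

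$$|\mathcal Eu|=|X|^ag,\qquad a=\frac\beta{p-1}\in\Big(-\frac1{p(p-1)},\,0\Big).$$

The integer $l$ was fixed before $p$, so the theorem holds with $n_0=k+l$. ∎
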